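# A counterexample to the plaque expansivity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, stably ergodic, dynamically coherent partially hyperbolic diffeomorphism of a closed 4-manifold whose center foliation is not plaque expansive. It is a $C^\infty$ limit of diffeomorphisms that robustly have no center, center-stable or center-unstable foliation. Thus the plaque expansivity conjecture is false, normally hyperbolic and normally expanded foliations need not persist, and dynamical coherence is not an open property.

## 1. Introduction

A diffeomorphism $g$ of a closed manifold is *partially hyperbolic* if it preserves a dominated splitting $E^s\oplus E^c\oplus E^u$ with $E^s$ uniformly contracted and $E^u$ uniformly expanded. Write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. A *foliation* means a $C^0$ foliation with $C^1$ leaves tangent to a continuous subbundle. An invariant foliation tangent to $E^c$ is *normally hyperbolic*, and one tangent to $E^{cs}$ is *normally expanded*. The map $g$ is *dynamically coherent* if $E^{cs}$ and $E^{cu}$ are tangent to invariant foliations.

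Let $\mathcal F$ be an invariant foliation. A *$\delta$-pseudo-orbit respecting $\mathcal F$* is a sequence $(x_n)_{n\in\mathbb Z}$ in which $x_{n+1}$ is at leafwise distance at most $\delta$ from $g(x_n)$. The foliation is *plaque expansive* if, for some $\delta>0$, any two such sequences with $\operatorname{dist}(x_n,y_n)\le\delta$ for all $n$ have $x_0$ and $y_0$ in a common small plaque.

### Previous results

Hirsch, Pugh and Shub [HPS, §7] proved that a normally hyperbolic, plaque expansive foliation persists under $C^1$ perturbation. Berger [Be1, Be2] extended this theory to endomorphisms and to stratifications of normally expanded laminations. His results on embedded laminations again assume plaque expansivity.

The *plaque expansivity conjecture* asserts that this hypothesis always holds. The problem goes back to [HPS]. It is posed in [Be1, Annex C], [HP, Question 1.4] and [Ma, §1], and is called "a fundamental open question" in [PSW, §2]. Plaque expansivity is known:

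- for $C^1$ foliations [HPS];
- when the dynamics along the leaves is Lyapunov stable [RRU1], with an extension in [Be1];
- for uniformly compact center foliations [Ca];
- for absolutely partially hyperbolic maps with quasi-isometric strong foliations [Ha];
- for discretized Anosov flows [Ma].

Dynamically incoherent diffeomorphisms are also known [BW1, RRU2, BGHP]. To my knowledge, no normally hyperbolic foliation was known to fail either plaque expansivity or persistence.

### The new result

**Theorem.** There are a closed 4-manifold $M$, a smooth volume on $M$, and $C^\infty$ divergence-free vector fields $X,T,Y$ with the following properties. For all sufficiently small $\kappa,\mu\ge0$, the time-one map $f_{\kappa,\mu}$ of $X+\kappa T+\mu Y$ is partially hyperbolic with $\dim E^s=\dim E^u=1$, and:

1. The map $f_{\kappa,0}$ is dynamically coherent. Each of its bundles $E^{cs},E^{cu},E^c$ is tangent to exactly one foliation. **None of these three foliations is plaque expansive.**
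2. If $\mu>0$, then for every $g$ in a $C^1$ neighborhood of $f_{\kappa,\mu}$, **none of $E^{cs}_g,E^{cu}_g,E^c_g$ is tangent to a foliation**, invariant or not.
3. If $\kappa>0$, then $f_{\kappa,0}$ is accessible and stably ergodic.
4. The map $f=f_{0,0}$ satisfies $\|Df^n|E^c\|\le C(1+|n|)$, so it is $r$-normally hyperbolic for every $r$. Its center bundle is log-Lipschitz. It is a $C^\infty$ limit of diffeomorphisms with plaque expansive center foliations.

*Accessible* means that any two points are joined by a path made of finitely many strong stable and strong unstable arcs. *Stably ergodic* means that every $C^1$-nearby volume-preserving $C^2$ diffeomorphism is ergodic.

By the cone criterion, an invariant bundle close to $E^c_g$ or $E^{cs}_g$ equals that bundle. So the theorem has the following consequences.

**Corollary.**

(a) The plaque expansivity conjecture is false, both for normally hyperbolic and for normally expanded foliations.

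(b) Such foliations need not persist. Plaque expansivity cannot be dropped from the persistence theorems of Hirsch–Pugh–Shub and Berger.

(c) Dynamical coherence is not $C^r$-open for any $1\le r\le\infty$, even among stably ergodic diffeomorphisms.

(d) A connected component of the set of partially hyperbolic diffeomorphisms can contain both plaque expansive systems and systems without a center foliation. This answers [Ma, Question 1] negatively.

### The idea

The map $f$ is the time-one map of the fiberwise geodesic flow on a bundle of hyperbolic surfaces over the circle. Two very close center-stable leaves correspond to two geodesic rays that stay together for a long distance $D$. Each iterate of $f$ reduces $D$ by one. For a suitable monodromy and suitable rays, one turn around the base circle doubles $D$. A pseudo-orbit with center jumps of size $\delta$ can make a turn in about $1/\delta$ steps. If $D$ is much larger than $1/\delta$, the two leaves never separate along this pseudo-orbit. A perturbation that produces a true drift around the circle forces them to merge.

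The fact that pseudo-Anosov stretching can force center leaves to merge was discovered in dimension three by Bonatti, Gogolev, Hammerlindl and Potrie [BGHP]. That work inspired the construction, although we do not use its results. Fiberwise geodesic flows on bundles appear in [FG]. The proof of accessibility is a version of Brin's quadrilateral argument.

## 2. The model

### 2.1. A periodic family of hyperbolic structures

Let $\Gamma=\langle a,b,c,d\mid [a,b][c,d]\rangle$ be the genus two surface group, with $[a,b]=aba^{-1}b^{-1}$. Since $[aba,ba]=[a,b]$, the formulas
$$\alpha(a)=aba,\qquad \alpha(b)=ba,\qquad \alpha(c)=c,\qquad \alpha(d)=d$$
define an automorphism of $\Gamma$. Its inverse satisfies
$$\alpha^{-1}(b)=bba^{-1},\qquad \alpha^{-1}(a^{-1})=ba^{-1}.\tag{1}$$
We also write $\alpha$ for the induced homeomorphism of the boundary circle $\partial\Gamma$.

The group $G=\mathrm{PSL}(2,\mathbb R)$ acts on the upper half-plane $\mathbb H$ and on $\mathbb P=\mathbb R\cup\{\infty\}$. Let $\rho_0:\Gamma\to G$ be the holonomy of a hyperbolic structure. The axes of $\rho_0(c)$ and $\rho_0(d)$ cross. After conjugating, $\rho_0(c)$ fixes $0$ and $\infty$, and $\rho_0(d)$ fixes two points $z_-<0<z_+$.

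Put $A=\rho_0(a)$ and $B=\rho_0(b)$. Keep the images of $c,d$ fixed. Deform the images of $(a,b)$ first through $(A,BA^s)$ and then through $(A(BA)^s,BA)$, with $0\le s\le1$. These are two Fenchel–Nielsen twists. They form a path of holonomies of hyperbolic structures from $\rho_0$ to $\rho_0\circ\alpha$. Parametrize it smoothly by $t\in[0,1]$, constant near the endpoints and the junction, and extend it to $t\in\mathbb R$ by
$$\rho_{t+1}=\rho_t\circ\alpha .$$

We use the following standard facts about a smooth family of closed hyperbolic surfaces (see [FM, BH] for background).

- The action $\gamma(t,z)=(t,\rho_t(\gamma)z)$ on $\mathbb R\times\mathbb H$ is free and properly discontinuous. Its quotient is a surface bundle over $\mathbb R$.
- The orbit maps $\gamma\mapsto\rho_t(\gamma)i$ are quasi-isometries, with uniform constants for $t\in[0,1]$.
- Their boundary maps $h_t:\partial\Gamma\to\mathbb P$ are the unique equivariant homeomorphisms, and $h_t(\xi)$ is continuous in $(t,\xi)$.

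Uniqueness gives $h_{t+1}=h_t\circ\alpha$.

### 2.2. The manifold and the map

On $\widehat M=\mathbb R\times G$ define
$$\gamma(t,k)=(t,\rho_t(\gamma)k),\qquad \sigma(t,k)=(t-1,k).$$
Then $\sigma\gamma\sigma^{-1}=\alpha(\gamma)$. The group $\Pi=\langle\Gamma,\sigma\rangle$ acts freely, properly discontinuously and cocompactly. Set
$$M=\Pi\backslash\widehat M .$$
The product of $dt$ and Haar measure defines a volume on $M$. The group $G$ acts on the right on $\widehat M$ and $M$, preserving volume. We use the same notation for objects on $M$ and their lifts to $\widehat M$.

Consider the following elements of $G$:
$$\varphi_s(z)=e^{-s}z,\qquad u_r(z)=z+r,\qquad v_r(z)=\frac z{1+rz},\qquad \iota(z)=-\frac1z .$$
Let $X,U,V$ be the vector fields generating the right actions of $\varphi_s,u_r,v_r$. They span $\ker dt$. Define
$$f(x)=x\varphi_1,\qquad R(x)=x\iota .$$
Then $Df(X)=X$, $Df(U)=eU$ and $Df(V)=e^{-1}V$. The involution $R$ preserves $t$ and satisfies $RfR=f^{-1}$.

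There is a smooth divergence-free vector field $Y$ on $M$ with $dt(Y)=1$. To see this, start with any $Y_0$ such that $dt(Y_0)=1$. All fibers of $M\to\mathbb R/\mathbb Z$ have the same volume, by Gauss–Bonnet. Hence $\operatorname{div}Y_0$ has mean zero on every fiber. Give the fibers the metric making $X,U,V$ orthonormal, and solve $\Delta w=\operatorname{div}Y_0$ fiberwise with mean zero. The solution is smooth on $M$. Subtract its fiberwise gradient from $Y_0$ to obtain $Y$.

**Lemma 1.** The map $f$ is partially hyperbolic with $E^u=\mathbb RU$ and $E^s=\mathbb RV$. Its center bundle is spanned by $X$ and a log-Lipschitz vector field $Z$ with $dt(Z)=1$. Moreover $\|Df^n|E^c\|\le C(1+|n|)$.

*Proof.* Since $f$ preserves $dt$, there are smooth functions $b_0,b_\pm$ on $M$ with
$$D_xf(Y)=Y+b_0(x)X+b_+(x)U+b_-(x)V .$$
Put
$$Z=Y-\Big(\sum_{n\ge0}e^{-n-1}\,b_+\circ f^n\Big)U+\Big(\sum_{n\ge1}e^{-n+1}\,b_-\circ f^{-n}\Big)V .$$
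Substitution gives $D_xf(Z)=Z+b_0(x)X$. This proves the invariance of the splitting and the linear bound. It follows that $\|Df^n\|\le Ce^{|n|}$. Between points at a small distance $\delta$, each of the two series therefore varies by at most $C\sum_{n\ge0}\min(\delta,e^{-n})=O(\delta\log(1/\delta))$. ∎

From now on we use the continuous Riemannian metric making $\nu Z,X,U,V$ orthonormal, where $\nu\in(0,1)$ is so small that $\|Df^{\pm1}|E^c\|\le 1.1$. Then $\|dt\|=\nu$.

### 2.3. The boundary seen from a point

For $x=(t,k)\in\widehat M$ define the homeomorphism
$$p_x=k^{-1}\circ h_t:\partial\Gamma\to\mathbb P .$$
Let $\sigma$ act on $\partial\Gamma$ as $\alpha$. Then, for $\Phi\in\Pi$,
$$p_{\Phi x}(\Phi\xi)=p_x\xi,\qquad p_{x\varphi_s}\xi=e^sp_x\xi,\qquad p_{xu_r}\xi=p_x\xi-r,\qquad p_{Rx}\xi=-1/p_x\xi .\tag{2}$$
By the first identity and cocompactness, $x\mapsto p_x$ is uniformly continuous, for the uniform distance between maps into the circle $\mathbb P$. We call this property *uniform continuity of $p$*. Define closed arcs
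$$J_r(x)=\{\xi\in\partial\Gamma:\ |p_x\xi|\le r\}.$$

## 3. Pseudo-orbits with and without drift

Fix $\varepsilon\in(0,1/100)$ with $3\varepsilon<|z_\pm|<1/(3\varepsilon)$. By (2) and uniform continuity, there is a small $\delta_0\in(0,1/2)$ such that $\operatorname{dist}(y,fx)\le2\delta_0$ implies
$$|p_y\xi-e\,p_x\xi|\le\varepsilon\qquad\text{whenever }\min(|p_x\xi|,|p_y\xi|)\le1/\varepsilon .\tag{3}$$

A *chain* is a sequence $\mathbf x=(x_n)_{n\ge0}$ in $\widehat M$ with $\operatorname{dist}(x_{n+1},fx_n)\le2\delta_0$ for all $n$. Since $2/e<3/4$, (3) gives
$$J_r(x_{n+1})\subset J_{3r/4}(x_n)\qquad(\varepsilon\le r\le1/\varepsilon).$$
Consequently the decreasing intersection
$$I(\mathbf x)=\bigcap_{n\ge0}J_r(x_n)\tag{4}$$
is the same for all $r\in[\varepsilon,1/\varepsilon]$. It is a nonempty closed arc, possibly a point.

**Lemma 2 (no drift).** If $t(x_n)$ is bounded, then $I(\mathbf x)$ is a point.

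*Proof.* Suppose it has two distinct endpoints. Both $J_1(x_n)$ and $J_2(x_n)$ decrease to it. So $p_{x_n}^{-1}(1)$ and $p_{x_n}^{-1}(2)$ converge to one endpoint, while $p_{x_n}^{-1}(-1)$ and $p_{x_n}^{-1}(-2)$ converge to the other. Write $x_n=(t_n,k_n)$ and pass to a subsequence along which $t_n$ converges. Then $k_n(1),k_n(2)$ have a common limit in $\mathbb P$, and $k_n(-1),k_n(-2)$ have a different common limit. This contradicts the invariance of the cross-ratio under $k_n$. ∎

The next lemma is the main mechanism. Consider the boundary points
$$\xi_*=a^{+\infty},\qquad \eta_*=a^{-\infty},\qquad \zeta_N=a^Nb^{+\infty}.$$
We have $\zeta_N\to\xi_*$. Also $\zeta_N\ne\xi_*$, because $a$ and $b$ have no common fixed point.

**Lemma 3 (drift).** Let $\mathbf x$ be a chain with $\xi_*\in I(\mathbf x)$ and $|p_{x_0}\eta_*|>1$. Suppose that $t(x_{n+1})\ge t(x_n)+\delta$ for some $\delta>0$ and all $n$. Then
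$$\sup_{n\ge0}|p_{x_n}\zeta_N-p_{x_n}\xi_*|\longrightarrow0\qquad(N\to\infty).$$
In particular $\zeta_N\in I(\mathbf x)$ for large $N$, so $I(\mathbf x)$ is not a point.

The same holds when $t(x_{n+1})\le t(x_n)-\delta$, provided $(a,b)$ is replaced by $(b,a^{-1})$ in the definition of $\xi_*,\eta_*,\zeta_N$.

*Proof.* Let $\chi:\Gamma\to\mathbb Z$ be the homomorphism with $\chi(a)=\chi(b)=1$ and $\chi(c)=\chi(d)=0$. Call a word *positive* if it uses only the letters $a,b$. The function $\chi$ is 1-Lipschitz on the Cayley graph, so positive words are geodesic. If $w$ is positive, then $\alpha(w)$ is positive and
$$\chi(\alpha w)\ge2\chi(w).\tag{5}$$
For $m\ge0$, let $\ell_m$ be the bi-infinite geodesic through the elements $\alpha^m(a)^j$, $j\in\mathbb Z$, obtained by repeating the positive word $\alpha^m(a)$. Its endpoints are $\alpha^m\eta_*$ and $\alpha^m\xi_*$.

*Step 1: locating the chain in the Cayley graph.* Fix an integer $m_0\ge\max(0,t(x_0))$. For each integer $m\ge m_0$, let $n(m)$ be the first $n$ with $t(x_n)\ge m$. One step of a chain moves a distance at most 2 and changes $t$ by at most 1. Hence
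$$t(x_{n(m)})\in[m,m+1],\qquad n(m+1)-n(m)\le1+1/\delta .$$
We have $|p_{x_n}\xi_*|\le\varepsilon$ for all $n$. We also have $|p_{x_n}\eta_*|>1$ for all $n$, since the arcs $J_1(x_n)$ decrease.

Write $\sigma^mx_{n(m)}=(\tau,k)$, with $\tau\in[0,1]$. By (2) and the last two inequalities, the hyperbolic geodesic from $h_\tau(\alpha^m\eta_*)$ to $h_\tau(\alpha^m\xi_*)$ passes within a bounded distance of $k(i)$. By the Morse lemma, there is a vertex $\gamma_m\in\ell_m$ such that $\rho_\tau(\gamma_m)i$ is within a bounded distance of $k(i)$. These bounds do not depend on $m$.

Put $\Phi_m=\gamma_m^{-1}\sigma^m$. There is therefore a compact set $C_0\subset\widehat M$ such that
$$\Phi_mx_n\in C_0\qquad\text{for all }m\ge m_0\text{ and }n(m)\le n\le n(m+1).\tag{6}$$
The element $\Phi_{m+1}\Phi_m^{-1}=\gamma_{m+1}^{-1}\alpha(\gamma_m)\sigma$ sends a point of $C_0$ into $C_0$. By proper discontinuity it takes finitely many values. Hence
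$$|\chi(\gamma_{m+1}^{-1}\alpha(\gamma_m))|\le C_1\tag{7}$$
for some constant $C_1$. Nothing so far depends on $N$.

*Step 2: the common segment stays long.* Put $w_m=\gamma_m^{-1}\alpha^m(a^N)$ and $D_m=\chi(w_m)$. Both $\gamma_m$ and $\alpha^m(a^N)$ lie on $\ell_m$. So if $D_m\ge0$, then $w_m$ is a positive word of length $D_m$. Since $w_{m+1}=\gamma_{m+1}^{-1}\alpha(\gamma_m)\,\alpha(w_m)$, (5) and (7) give
$$D_{m+1}\ge2D_m-C_1\qquad\text{whenever }D_m\ge0 .$$
Now $D_{m_0}\to\infty$ as $N\to\infty$. Once $D_{m_0}\ge C_1$, induction gives $D_m\ge D_{m_0}$ for every $m\ge m_0$.

*Step 3: conclusion.* The points $\Phi_m\xi_*$ and $\Phi_m\zeta_N$ are the endpoints of the geodesic rays
$$w_m\,\alpha^m(a)\,\alpha^m(a)\cdots\qquad\text{and}\qquad w_m\,\alpha^m(b)\,\alpha^m(b)\cdots .$$
These rays start at the identity and share their first $D_m$ edges. So the distance between their endpoints tends to zero as $N\to\infty$, uniformly in $m$. Since $p$ is uniformly continuous on $C_0\times\partial\Gamma$, (2) and (6) prove the claim for $n\ge n(m_0)$. For the finitely many remaining $n$, use $\zeta_N\to\xi_*$. Then (4) with $r=1$ gives $\zeta_N\in I(\mathbf x)$ for large $N$.

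For negative drift, replace $t,\sigma,\alpha$ by $-t,\sigma^{-1},\alpha^{-1}$. By (1), $\alpha^{-1}$ preserves words in the letters $b,a^{-1}$ and at least doubles their length. The same proof applies with $\chi(b)=\chi(a^{-1})=1$. ∎

## 4. An integrability criterion near $f$

### 4.1. A neighborhood of $f$

A *u-arc of size $\ell$* is a $C^1$ curve $\omega:[0,\ell]\to\widehat M$ with $\omega'=U+w$, where $w\in E^{cs}_f$ and $\|w\|\le\theta$. For small $\theta$ and $\ell\le1$, the point $\omega(\ell)$ is uniformly close to $\omega(0)u_\ell$. We fix $\theta>0$ so small that, for $\ell\le1$,
$$|p_{\omega(0)}\xi-p_{\omega(\ell)}\xi-\ell|\le\varepsilon\qquad\text{whenever }\min(|p_{\omega(0)}\xi|,|p_{\omega(\ell)}\xi|)\le\varepsilon .\tag{8}$$

Fix an open $C^1$ neighborhood $\mathcal U$ of $f$ that is invariant under the involution $g\mapsto g^\dagger=Rg^{-1}R$. Lift each $g\in\mathcal U$ to the map of $\widehat M$ close to $f$. This lift commutes with $\Pi$. By Lemma 1 and the continuity of dominated splittings, we may take $\mathcal U$ so small that the following hold for all $g\in\mathcal U$.

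- **(U1)** $\operatorname{dist}(gx,fx)\le\delta_0$ for all $x$. Hence forward $\delta_0$-pseudo-orbits of $g$ are chains.
- **(U2)** $g$ is partially hyperbolic, with $\|Dg|E^s_g\|\le\frac12$, $\|Dg^{-1}|E^u_g\|\le\frac12$ and $\|Dg^{\pm1}|E^c_g\|\le\frac65$.
- **(U3)** Up to parametrization, $g$ sends a u-arc of size $\ell$ to a u-arc of size between $2\ell$ and $3\ell$. The bundle $E^u_g$ lies in the interior of the cone defining u-arcs.
- **(U4)** $\|dt|E^c_g\|\ge\nu/2$. The line $E^c_g\cap\ker dt$ is spanned by $X+\lambda_+U+\lambda_-V$. The plane $E^{cs}_g\cap\ker dt$ is spanned by $X+\lambda U$ and $V+\lambda'U$. The four coefficients are continuous and bounded by $\varepsilon/4$ in absolute value.

Let $I_g(x)$ be the arc (4) of the chain $(g^nx)_{n\ge0}$. Then
$$I_g(gx)=I_g(x),\qquad I_g(\Phi x)=\Phi I_g(x),\qquad I_g(x)\subset J_\varepsilon(x),$$
and the set $\{(x,\xi):\xi\in I_g(x)\}$ is closed.

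Call $g$ *forward sharp* if every $I_g(x)$ is a point. Call it *sharp* if both $g$ and $g^\dagger$ are forward sharp. We will show that sharpness is equivalent to dynamical coherence.

**Lemma 4.**

(i) If $x,y$ are the ends of a u-arc of size in $(0,1]$, then $I_g(x)\cap I_g(y)=\varnothing$.

(ii) Let $\Xi:\widehat M\to\partial\Gamma$ be continuous, with $\Xi(x)\in I_g(x)$ for all $x$. Then $\Xi(\{xu_r:|r|\le1/2\})$ contains $J_{1/4}(x)$ for every $x$, and $g$ is forward sharp.

*Proof.* (i) Iterate until the size lies in $[1/3,1]$. A common point of the two sets would give $1/3\le3\varepsilon$, by (8).

(ii) By (2), the continuous real function $r\mapsto p_x\Xi(xu_r)$ differs from $r$ by at most $\varepsilon$. The first assertion follows from the intermediate value theorem. In particular every $\xi\in I_g(x)$ equals $\Xi(xu_r)$ for some $|r|\le1/2$. Part (i) forces $r=0$. ∎

### 4.2. Every complete leaf has a point at infinity

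We use an elementary fact.

> **(∗)** Let $N$ be a $C^1$ manifold with a complete continuous Riemannian metric. Let $F:N\to\mathbb P$ be $C^1$, with $\|dF\|\ge1/2$ on $\{|F|<r\}$, and let $N'$ be a component of this set. Then $N'\cap F^{-1}(0)$ is nonempty and connected, and every point of $N'$ is within distance $4r$ of it.

To prove it, choose a compatible smooth structure and a smooth vector field on $N'$ of norm at most 1 along which $dF\ge1/4$. By completeness, flowing forward or backward to the zero level defines a continuous retraction of $N'$ onto that level. It moves points by at most $4r$.

**Lemma 5.** Let $g\in\mathcal U$. Let $W\subset\widehat M$ be a complete, connected, injectively immersed $C^1$ manifold whose tangent bundle is $E^c_g$ or $E^{cs}_g$. There is a unique $\xi(W)\in\partial\Gamma$ with $|p_x\xi(W)|\le1$ for all $x\in W$. Moreover $\xi(W)\in I_g(x)$ for all $x\in W$.

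*Proof.* Fix $\delta_1\in(0,1)$ such that
$$|p_x\xi|\le\varepsilon\ \text{ and }\ \operatorname{dist}(x,y)\le4\delta_1\quad\Longrightarrow\quad|p_y\xi|\le1 .\tag{9}$$

*Step 1: curves.* A *line* is a $C^1$ curve $\omega:\mathbb R\to\widehat M$ with $\omega'=X+\lambda_+U+\lambda_-V$ and $|\lambda_\pm|\le\varepsilon/4$. For fixed $\xi$, the map $p=p_x\xi$ is smooth on each level of $t$, and $Xp=p$, $Up=-1$, $Vp=p^2$. So $P(s)=p_{\omega(s)}\xi$ satisfies
$$P'=P-\lambda_++\lambda_-P^2 .$$
Thus $|P|$ is strictly increasing where $|P|=\varepsilon$, and the arcs $J_\varepsilon(\omega(s))$ decrease with $s$. Let $\xi(\omega)$ be a point of their intersection.

The difference of two solutions with values in $[-1,1]$ grows at exponential rate at least $1/2$. So $\xi(\omega)$ is the only point $\xi$ with $|p_{\omega(s)}\xi|\le1$ for all $s\ge0$.

*Step 2: one level of $t$.* Let $N$ be a component of $W\cap\{t=\tau\}$. By (U4), it is a complete $C^1$ submanifold. We claim that $N$ is a union of lines with a common value of $\xi(\omega)$. We call this value $\xi(N)$.

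In the center case, $N$ is the image of a single line.

In the center-stable case, Peano's theorem and completeness give, for each $x\in N$, a line $\omega_x$ in $N$ with $\omega_x(0)=x$ and $\omega_x'=X+\lambda U$. Fix $x$, let $\eta=p_x^{-1}(\infty)$, and put $F(y)=1/p_y\eta$. Then
$$(X+\lambda U)F=-F+\lambda F^2,\qquad (V+\lambda'U)F=-1+\lambda'F^2 .$$
By the second formula, (∗) applies to the component $N'$ of $\{y\in N:|F(y)|<\delta_1\}$ containing $x$. By the first formula, the zero level in $N'$ is tangent to $X+\lambda U$. Being connected, it is the image of $\omega_x$. Hence (9) gives $|p_y\xi(\omega_x)|\le1$ for all $y\in N'$.

The first formula also shows that $\omega_y(s)\in N'$ for all $y\in N'$ and $s\ge0$. By Step 1, $\xi(\omega_y)=\xi(\omega_x)$. So $y\mapsto\xi(\omega_y)$ is locally constant, which proves the claim.

*Step 3: varying $t$.* Let $N_x$ be the component of a level of $t|_W$ that contains $x$. Apply (∗) to $F=(t-t(x))/\nu$ and to the component $W'$ of $\{|F|<\delta_1\}$ containing $x$. Its zero level is $N_x$, so (9) gives $|p_y\xi(N_x)|\le1$ on $W'$. If $y\in W'$, then $N_y\subset W'$, and Step 1 gives $\xi(N_y)=\xi(N_x)$.

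Thus $\xi(N_x)$ is a constant $\xi(W)$, and $|p_x\xi(W)|\le\varepsilon$ on $W$. Uniqueness follows from Step 1.

*Step 4: iteration.* The manifold $gW$ satisfies the same hypotheses as $W$. By (3), $|p_y\xi(W)|\le1$ on $gW$. Hence $\xi(gW)=\xi(W)$. By induction, $|p_{g^nx}\xi(W)|\le\varepsilon$ for all $x\in W$ and $n\ge0$. ∎

### 4.3. The criterion

If $g$ is forward sharp, write $I_g(x)=\{\Xi^+(x)\}$. The map $\Xi^+$ has closed graph, so it is continuous. It is $g$-invariant and $\Pi$-equivariant. If $g$ is sharp, also write $I_{g^\dagger}(Rx)=\{\Xi^-(x)\}$. The map $\Xi^-$ has the same three properties, and
$$|p_x\Xi^+(x)|\le\varepsilon,\qquad |p_x\Xi^-(x)|\ge1/\varepsilon .\tag{10}$$
Note that $R$ carries $E^{cu}_g$ to $E^{cs}_{g^\dagger}$ and $E^c_g$ to $E^c_{g^\dagger}$.

**Proposition 6.** Let $g\in\mathcal U$.

(i) If $E^{cs}_g$ or $E^c_g$ is tangent to a foliation, then $g$ is forward sharp.

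(ii) If $g$ is sharp, then $g$ is dynamically coherent. Each of $E^{cs}_g,E^{cu}_g,E^c_g$ is tangent to exactly one foliation. Their leaves in $\widehat M$ are the components of the level sets of $\Xi^+$, $\Xi^-$ and $(\Xi^-,\Xi^+)$, respectively.

*Proof.* (i) Since $M$ is compact, the leaves $W(x)$ of the lifted foliation are complete. Put $\Xi(x)=\xi(W(x))\in I_g(x)$. Suppose $x_j\to x$ and $\Xi(x_j)\to\xi$. Every $y\in W(x)$ is a limit of points of $W(x_j)$, so $|p_y\xi|\le\varepsilon$. The uniqueness in Lemma 5 gives $\xi=\Xi(x)$. Thus $\Xi$ is continuous, and Lemma 4(ii) applies.

(ii) Take a small flow box $(y,r)\mapsto yu_r$ for $U$, with $y$ in a transverse 3-disc. By Lemma 4(i), the continuous map $(y,r)\mapsto(y,\Xi^+(yu_r))$ is injective. By invariance of domain it is a chart. So the level sets of $\Xi^+$ are locally graphs $r=\psi_\xi(y)$, with $\psi$ jointly continuous.

Let $x_j\to x$ in one level set, with secant directions converging to a direction $w$. Suppose $w\notin E^{cs}_g(x)$. By domination and (U3), some iterate $Dg^n(w)$ lies in the interior of the cone defining u-arcs. For large $j$, the image under $g^n$ of the straight segment between $x$ and $x_j$ is then a u-arc of size at most 1, up to orientation. This contradicts Lemma 4(i).

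So all limit secants lie in the hyperplane $E^{cs}_g(x)$, which is transverse to $U$. It follows that $\psi_\xi$ is differentiable, with graph tangent to $E^{cs}_g$. Its derivative is jointly continuous because $E^{cs}_g$ is continuous. This gives an invariant foliation tangent to $E^{cs}_g$, and it descends to $M$.

The same argument for $g^\dagger$ gives the center-unstable foliation. The two foliations are transverse, and their intersection is the center foliation. By Lemma 5, each leaf of any foliation tangent to one of the three bundles lies in one of the stated level sets. This proves uniqueness. ∎

Locally, a level set of $(\Xi^-,\Xi^+)$ is the intersection of two transverse $C^1$ graphs, hence a single plaque. Cocompactness gives the following.

> **(∗∗)** For every $\delta>0$ there is $\delta'>0$ such that two points at distance at most $\delta'$ with the same values of $\Xi^\pm$ are at distance at most $\delta$ in one center leaf.

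**Lemma 7.** Let $g\in\mathcal U$ be sharp. On each strong unstable leaf $W^u(x)\subset\widehat M$, the map $\Xi^-$ is constant and $\Xi^+$ is a homeomorphism onto $\partial\Gamma\setminus\{\Xi^-(x)\}$. The point
$$\mathsf u(x,\xi)\in W^u(x)\quad\text{with}\quad\Xi^+(\mathsf u(x,\xi))=\xi$$
depends continuously on $(x,\xi)$. Symmetrically, $\Xi^+$ is constant on $W^s(x)$, and for $\eta\ne\Xi^+(x)$ there is a unique point $\mathsf s(x,\eta)\in W^s(x)$ at which $\Xi^-=\eta$. It depends continuously on $(x,\eta)$.

*Proof.* If two forward orbits are asymptotic, then $J_\varepsilon(g^nx)\subset J_1(g^ny)$ for large $n$. So $\Xi^+$ is constant on stable leaves, and symmetrically $\Xi^-$ is constant on unstable leaves.

After backward iteration, any two distinct points of $W^u(x)$ are the ends of a short u-arc. So $\Xi^+$ is injective on $W^u(x)$, by Lemma 4(i).

By (8) and the intermediate value theorem, $\Xi^+(W^u(y))\supset J_{1/4}(y)$ for every $y$. By invariance, $\Xi^+(W^u(x))$ contains $J_{1/4}(g^{-n}x)$ for all $n\ge0$. A point $\xi$ outside all these arcs satisfies $|p_{Rg^{-n}x}\xi|\le4$ for all $n\ge0$, so it equals $\Xi^-(x)$. That value is omitted, by (10).

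Finally, the unstable leaves are the orbits of a continuous flow. Along these orbits $\Xi^+$ is strictly monotone, and it is jointly continuous in the initial point and the time. Hence $\mathsf u$ is continuous. ∎

By cocompactness, the distance from $x$ to $\mathsf u(x,\xi)$ along the unstable leaf tends to zero uniformly as $|p_x\xi-p_x\Xi^+(x)|\to0$.

## 5. Failure of persistence and of plaque expansivity

For $g\in\mathcal U$, the function $t\circ g-t$ descends to $M$.

**Proposition 8.** Let $g\in\mathcal U$.

(i) If $t\circ g>t$ everywhere, then none of $E^{cs}_g,E^{cu}_g,E^c_g$ is tangent to a foliation.

(ii) If $t\circ g\ge t$ everywhere and $g$ is sharp, then none of its center-stable, center-unstable and center foliations is plaque expansive.

*Proof.* Suppose that $g$ is forward sharp. Choose $y\in\widehat M$ with $p_y\xi_*=0$ and $p_y\eta_*=\infty$. By Lemma 4(ii), some point $x_0=yu_r$ satisfies
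$$\Xi^+(x_0)=\xi_*,\qquad p_{x_0}\eta_*=\infty .\tag{11}$$

(i) By compactness, $t\circ g-t$ has a positive lower bound. If $g$ were forward sharp, Lemma 3 would apply to the orbit of the point (11) and show that $I_g(x_0)$ is not a point. So $g$ is not forward sharp. Since $t\circ g^\dagger<t$, the second half of Lemma 3 shows in the same way that $g^\dagger$ is not forward sharp. Apply Proposition 6(i) to $g$ and to $g^\dagger$.

(ii) Let $\delta\in(0,\delta_0)$ and start from the point (11). For $n<0$ put $x_n=g^nx_0$. For $n\ge0$, use (U4) to choose $x_{n+1}$ in the center leaf of $gx_n$, at leafwise distance at most $\delta$, with
$$t(x_{n+1})\ge t(gx_n)+\nu\delta/4\ge t(x_n)+\nu\delta/4 .$$
Then $(x_n)_{n\ge0}$ is a chain, and $\Xi^+(x_n)=\xi_*$ for all $n$. So Lemma 3 applies to it. For large $N$ put
$$y_n=\mathsf u(x_n,\zeta_N),\qquad n\in\mathbb Z .$$
By Lemma 3 and the remark after Lemma 7, the unstable distance from $x_n$ to $y_n$ tends to zero as $N\to\infty$, uniformly in $n\ge0$. For $n<0$ we have $y_n=g^ny_0$, and the same holds by backward contraction. So for large $N$,
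$$\operatorname{dist}(x_n,y_n)\le\delta,\qquad \operatorname{dist}(gy_n,y_{n+1})\le2\delta\qquad(n\in\mathbb Z).$$
The points $gy_n$ and $y_{n+1}$ have the same values of $\Xi^\pm$. By (∗∗), they lie in one center leaf when $\delta$ is small, at a leafwise distance tending uniformly to zero with $\delta$.

Project both sequences to $M$. We obtain two pseudo-orbits respecting the center foliation, with arbitrarily small jumps, that stay arbitrarily close for all time. The points $x_0\neq y_0$ are joined by an arbitrarily short unstable arc, so they are not in a common small center-stable plaque. Hence neither the center nor the center-stable foliation is plaque expansive.

For the center-unstable foliation, apply the same argument to $g^\dagger$, with jumps that decrease $t$. ∎

The map $f$ preserves $t$, so it is sharp by Lemma 2. Propositions 6 and 8 therefore already prove parts 1 and 2 of the theorem for $\kappa=0$.

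**Proposition 9.** For small $\mu>0$, the time-one map $g$ of $X+\mu\sin(2\pi t)\,Y$ has a plaque expansive center foliation.

*Proof.* The map $g$ acts on the coordinate $t\in\mathbb R$ as the time-one map of $\dot t=\mu\sin2\pi t$. For small $\delta$, every $\delta$-pseudo-orbit of this map of $\mathbb R$ is bounded in both time directions. In particular $g$ is sharp, by Lemma 2.

Take two $\delta$-close $\delta$-pseudo-orbits respecting the center foliation, and lift them to such sequences $(x_n),(y_n)$ in $\widehat M$. The maps $\Xi^\pm$ are constant along each sequence. For small $\delta$, both $\Xi^+(x_0)$ and $\Xi^+(y_0)$ lie in $J_1(x_n)$ for all $n\ge0$. By Lemma 2 they are equal. Symmetrically $\Xi^-(x_0)=\Xi^-(y_0)$. Now apply (∗∗). ∎

## 6. Stably ergodic examples

We now add a drift supported over the handle on which $\alpha$ is the identity. This will create accessibility without destroying sharpness.

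### 6.1. The vector field $T$

Let $\Gamma_2=\langle c,d\rangle$, and let $\Lambda\subset\partial\Gamma$ be its limit set. The restriction $\rho_t|\Gamma_2$ is independent of $t$, hence so is $h_t|\Lambda$. We identify $\Lambda$ with its image in $\mathbb P$.

Let $K\subset\mathbb H$ be the convex hull of $\Lambda$. It contains $i$ in its interior, because $z_-,0,z_+,\infty\in\Lambda$. For every $t$, the quotient $\rho_0(\Gamma_2)\backslash K$ is an embedded one-holed torus with geodesic boundary in $\rho_t(\Gamma)\backslash\mathbb H$. Thus
$$\rho_t(\gamma)K\cap K=\varnothing\qquad(\gamma\in\Gamma\setminus\Gamma_2).\tag{12}$$

For distinct $\eta,\xi\in\Lambda$, let
$$L(\eta,\xi)=\{k\in G:\ k(\infty)=\eta,\ k(0)=\xi\}.$$
This is one orbit of the geodesic flow $k\mapsto k\varphi_s$. Let $\Omega$ be the union of all these orbits. The group $\rho_0(\Gamma_2)$ acts cocompactly on $\Omega$.

The fixed points of nontrivial elements of $\Gamma_2$ form infinitely many $\Gamma_2$-orbits, each dense in $\Lambda$. Choose five such points in distinct orbits: $\eta_0,\eta_1$ very close to $\infty$, and $\xi_0,\xi_1,\xi_2$ very close to $0$. Arrange also that no nontrivial element fixes both $\eta_1$ and $\xi_1$. Write $L_{ij}=L(\eta_i,\xi_j)$.

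In $\rho_0(\Gamma_2)\backslash G$ the six orbits $L_{ij}$ are distinct, and $L_{11}$ is not periodic. Each of them accumulates only on periodic orbits. Hence $L_{11}$ is disjoint from the closures of the other five. We can therefore choose $k_1\in L_{11}$ close to the identity and a closed ball $\mathcal B\subset G$ around $k_1$ such that:

- **(B1)** $k(i)\in K$ for all $k\in\mathcal B$. The translates $\rho_0(\gamma)\mathcal B$, $\gamma\in\Gamma_2$, are pairwise disjoint and miss the five orbits $L_{ij}\ne L_{11}$.
- **(B2)** For $k\in\mathcal B$, the numbers $k^{-1}(z_-)$ and $k^{-1}(z_+)$ have opposite signs and absolute values in $(3\varepsilon,1/(3\varepsilon))$.

Let $\beta\ge0$ be a smooth function on $G$ supported in $\mathcal B$, with $\beta(k_1)>0$. By (12) and (B1), the $\Gamma$-translates of $\mathbb R\times\mathcal B$ are pairwise disjoint. The vector field $\beta(k)\partial_t$ is divergence-free and $\sigma$-invariant. The sum of its $\Gamma$-translates is thus a smooth divergence-free vector field $T$ on $M$, with $dt(T)\ge0$.

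In the rest of this section, $g=f_{\kappa,0}$ is the time-one map of $X+\kappa T$, where $\kappa>0$ is so small that $g\in\mathcal U$.

**Proposition 10.** The map $g$ is sharp.

*Proof.* Let $x_n=g^nx$. If the forward flow orbit of $x$ eventually avoids $\operatorname{supp}T$, then $t(x_n)$ is eventually constant, and $I_g(x)$ is a point by Lemma 2.

Otherwise, for infinitely many $n$ there are $s\in[0,1]$ and $\gamma_n\in\Gamma$ with $x_n\varphi_s\in\gamma_n(\mathbb R\times\mathcal B)$. Let $d_\pm\in\partial\Gamma$ be the fixed points of $d$, so that $h_t(d_\pm)=z_\pm$ for all $t$. By (2),
$$p_{x_n}(\gamma_nd_\pm)=e^{-s}k^{-1}(z_\pm)\qquad\text{for some }k\in\mathcal B .$$
By (B2), the points $\gamma_nd_-$ and $\gamma_nd_+$ lie in different components of $J_{1/\varepsilon}(x_n)\setminus J_\varepsilon(x_n)$. By (4), they converge to the two ends of $I_g(x)$, while staying outside $I_g(x)$.

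The lifts of a closed geodesic are locally finite. So the $\Gamma$-orbit of $(d_-,d_+)$ has no accumulation point in the space of pairs of distinct boundary points. Hence the two ends of $I_g(x)$ coincide.

For $g^\dagger$, apply the same argument to the points $Rg^{-n}x$. The corresponding values of $p$ are $-1/(e^sk^{-1}(z_\pm))$ with $s\in[0,1]$. They again have opposite signs and absolute values in $(\varepsilon,1/\varepsilon)$. ∎

### 6.2. Accessibility

**Proposition 11.** The map $g$ is accessible.

*Proof.* We work in $\widehat M$. Put $\hat\beta(k)=\sum_{\gamma\in\Gamma_2}\beta(\rho_0(\gamma)k)$. By (12), $T=\hat\beta\,\partial_t$ on $\mathbb R\times\Omega$. So this set is invariant, and the flow on it is
$$(t,k)\longmapsto\Big(t+\kappa\int_0^s\hat\beta(k\varphi_r)\,dr,\ k\varphi_s\Big).\tag{13}$$
In particular each plane $P_{ij}=\mathbb R\times L_{ij}$ is invariant, and $(\Xi^-,\Xi^+)=(\eta_i,\xi_j)$ on it. It is a closed connected surface, so by Proposition 6 it is a component of this level set.

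*Step 1: every point is accessible from $P_{00}$.* Let $\mathcal N=\{x:|p_x\xi_0|\le1\}$. This set is connected: it is obtained by the action of $u_r$, $|r|\le1$, from $\mathbb R\times\{k:k(0)=\xi_0\}$. By (10) and Lemma 7, the map
$$x\longmapsto\mathsf s(\mathsf u(x,\xi_0),\eta_0)\tag{14}$$
is a continuous retraction of $\mathcal N$ onto the level set $\{\Xi^-=\eta_0,\ \Xi^+=\xi_0\}$. So that level set is connected, and equals $P_{00}$.

Any point of $\widehat M$ can be moved along its stable leaf so that $\Xi^-\ne\xi_0$. Formula (14) then joins it to $P_{00}$.

*Step 2: two translations of $P_{00}$.* Choose disjoint arcs $A^-,A^+\subset\partial\Gamma$ containing the $\eta_i$ and the $\xi_j$, respectively. For $z\in P_{00}$ and $(\eta,\xi)\in A^-\times A^+$, put
$$Q_{\eta,\xi}(z)=\mathsf s\big(\mathsf u\big(\mathsf s(\mathsf u(z,\xi),\eta),\xi_0\big),\eta_0\big)\in P_{00}.$$
This point is accessible from $z$ and depends continuously on $(\eta,\xi)$. It equals $z$ when $(\eta,\xi)=(\eta_0,\xi_0)$.

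We compute $Q_j=Q_{\eta_1,\xi_j}$ for $j=1,2$. It passes through
$$P_{00}\xrightarrow{\ u\ }P_{0j}\xrightarrow{\ s\ }P_{1j}\xrightarrow{\ u\ }P_{10}\xrightarrow{\ s\ }P_{00}.$$
Let $k,k'\in\Omega$. If $k'=kv_r$, then $(t,k)$ and $(t',k')$ lie on one strong stable leaf when
$$t'-t=\kappa\int_0^\infty\big(\hat\beta(k\varphi_s)-\hat\beta(k'\varphi_s)\big)\,ds .$$
Indeed, $\hat\beta$ is Lipschitz for a left-invariant metric, and $\partial_t$ is bounded on $\mathbb R\times\Omega$ by cocompactness. So (13) shows that the two orbits approach each other at rate $O(e^{-s})$. By (U2) this is faster than any center contraction, so the points lie on one strong stable leaf. Likewise, if $k'=ku_r$, the two points lie on one strong unstable leaf when
$$t'-t=\kappa\int_{-\infty}^0\big(\hat\beta(k'\varphi_s)-\hat\beta(k\varphi_s)\big)\,ds .$$
By (B1), $Q_2$ therefore preserves $t$, while $Q_1$ changes $t$ by the constant
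$$\tau=-\kappa\int_{-\infty}^{\infty}\hat\beta(k_1\varphi_s)\,ds\ne0 .$$

On the $G$-coordinate, each of the four steps is a horocyclic holonomy between two orbits, and commutes with the geodesic flow. So $Q_j$ acts on $L_{00}$ by $k\mapsto k\varphi_{s_j}$ for a constant $s_j$. Starting from $k$ near the identity, we get
$$u_{r_1}v_{r_2}=\varphi_{s_j}v_{-r_4}u_{-r_3},$$
where $r_1,r_2$ are small and nonzero. Comparing upper-left matrix entries gives $e^{-s_j/2}=1+r_1r_2$. Hence $s_j\ne0$.

In the coordinates $(t,s)$ on $P_{00}\cong\mathbb R^2$, the maps $Q_1$ and $Q_2$ are thus the translations by the independent vectors $(\tau,s_1)$ and $(0,s_2)$.

*Step 3: $P_{00}$ lies in one accessibility class.* Let $z,z'\in P_{00}$. Varying $(\eta,\xi)$ gives a path in $P_{00}$ from $z$ to $Q_1z$ inside the accessibility class of $z$. Likewise there is a path in $P_{00}$ from $z'$ to $Q_2z'$ inside the class of $z'$. In the torus $P_{00}/\langle Q_1,Q_2\rangle$, these paths project to loops with intersection number $\pm1$, so the loops meet. Since $Q_1^{\pm1}$ and $Q_2^{\pm1}$ preserve every accessibility class, $z$ and $z'$ are in the same class. Together with Step 1, this proves the proposition. ∎

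## 7. Proof of the theorem

Take $\kappa,\mu\ge0$ so small that $f_{\kappa,\mu}\in\mathcal U$. Since $dt(X)=0$, $dt(T)\ge0$ and $dt(Y)=1$, we have
$$t\circ f_{\kappa,\mu}\ge t+\mu .$$

**Part 1.** The map $f_{\kappa,0}$ is sharp, by Lemma 2 if $\kappa=0$ and by Proposition 10 if $\kappa>0$. Apply Propositions 6(ii) and 8(ii).

**Part 2.** If $\mu>0$, the inequality $t\circ g>t$ holds for all $g$ near $f_{\kappa,\mu}$. Apply Proposition 8(i).

**Part 3.** Accessibility is Proposition 11. Avila and Viana [AV] proved that accessibility is $C^1$-open among partially hyperbolic diffeomorphisms with two-dimensional center. Burns and Wilkinson [BW2] proved that a volume-preserving, accessible, center bunched $C^2$ partially hyperbolic diffeomorphism is ergodic. Center bunching holds throughout $\mathcal U$ by (U2), since $\frac12\cdot(\frac65)^2<1$. So $f_{\kappa,0}$ is stably ergodic.

**Part 4.** This is Lemma 1 together with Proposition 9. ∎

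**Other dimensions.** Taking the product with the identity of a closed manifold $N$ gives counterexamples to plaque expansivity, persistence and openness of dynamical coherence for every center dimension at least two. Indeed, a foliation tangent to $E^c_g\oplus TN$ would induce a foliation tangent to $E^c_g$ on a slice $M\times\{\mathrm{pt}\}$. The construction uses two center directions, and it does not decide the case of a one-dimensional center.

## References

- **[AV]** A. Avila, M. Viana, *Stable accessibility with 2-dimensional center*, Astérisque 416 (2020).
- **[Be1]** P. Berger, *Persistence of stratification of normally expanded laminations*, arXiv:0710.5181.
- **[Be2]** P. Berger, *Persistence of laminations*, arXiv:0807.4952.
- **[BGHP]** C. Bonatti, A. Gogolev, A. Hammerlindl, R. Potrie, *Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence*, Geom. Topol. 24 (2020); arXiv:1706.04962.
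- **[BH]** M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- **[BW1]** K. Burns, A. Wilkinson, *Dynamical coherence and center bunching*, Discrete Contin. Dyn. Syst. 22 (2008).
- **[BW2]** K. Burns, A. Wilkinson, *On the ergodicity of partially hyperbolic systems*, Ann. of Math. 171 (2010).
- **[Ca]** P. Carrasco, *Compact dynamical foliations*, Ergodic Theory Dynam. Systems 35 (2015).
- **[FG]** F. T. Farrell, A. Gogolev, *On bundles that admit fiberwise hyperbolic dynamics*, arXiv:1403.4221.
- **[FM]** B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
- **[Ha]** A. Hammerlindl, *Quasi-isometry and plaque expansiveness*, Canad. Math. Bull. 54 (2011).
- **[HP]** A. Hammerlindl, R. Potrie, *Partial hyperbolicity and classification: a survey*, arXiv:1511.04471.
- **[HPS]** M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.
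- **[Ma]** S. Martinchich, *Global stability of discretized Anosov flows*, arXiv:2204.03825.
- **[PSW]** C. Pugh, M. Shub, A. Wilkinson, *Hölder foliations, revisited*, arXiv:1112.2646.
- **[RRU1]** F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, *A survey of partially hyperbolic dynamics*, Fields Inst. Commun. 51 (2007).
- **[RRU2]** F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, *A non-dynamically coherent example on $\mathbb T^3$*, Ann. Inst. H. Poincaré Anal. Non Linéaire 33 (2016).
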